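# The GL(n) Quantum Matrix Groups and Belavin–Drinfeld Triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider R-matrices of Hecke type in $n$ dimensions whose odd quantum plane has the classical Poincaré series. We show that the even planes and the matrix algebra then have the classical series too, also at roots of unity. This includes the two GL(3) cases left open by Ewen and Ogievetsky. For every $n$ we classify these R-matrices when $q$ is not a root of unity, and when $q^2$ has order greater than $\pi\sqrt{(n^3-n)/6}$. They are exactly the Gerstenhaber–Giaquinto–Schack matrices, with one connected family for each Belavin–Drinfeld triple.

## Introduction

Many quantum groups of GL($n$) type are known. Belavin and Drinfeld [BD] labelled the non-skewsymmetric classical r-matrices by combinatorial triples. Gerstenhaber, Giaquinto and Schack [GGS] proposed an R-matrix for each of them, and Schedler [Sch], using the twists of [ESS], proved that these GGS matrices solve the Yang–Baxter equation. Here we ask whether there are any others.

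In three dimensions Ewen and Ogievetsky [EO] solved the equations case by case. Ohn [Oh] treated the related problem for SL(3), and particular quantum planes were studied further in [Sk2, SS]. The classification results known to us for general $n$ need additional structure. They concern first order deformations of the multiparameter R-matrix [FG], formal deformations with a classical limit [KKPS], or compact quantum groups [NY].

We fix a complex number $q$ and assume only that the odd plane has the classical Poincaré series. No classical limit, ordering, triangularity or unitarity is required. We prove that the GGS matrices are the only solutions, for every $n$ and all $q$ outside an explicit finite set of roots of unity depending on $n$. Some exceptions are necessary, as the solutions of [EO] show. We do not determine the exact exceptional set; section 5 says what remains open.

The proof needs the Poincaré series of the matrix algebra. This is known when $q$ is not a root of unity [Gu, Hai]. At roots of unity Skryabin [Sk1] studied these algebras under an extra condition on the Hecke algebra modules $V^{\otimes m}$, and in [EO] the series remained unproved for the solutions C and C′. We determine it without extra conditions.

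Section 1 treats the Poincaré series. Section 2 computes the eigenvalues of a characteristic matrix, which provide a grading preserved by the R-matrix. Section 3 shows that the R-matrix has a Gauss decomposition for this grading, and that one Gauss factor twists it into a multiparameter R-matrix. Section 4 begins with the classification, stated in theorem 2 and illustrated in table 1, and proves it by finding all such twists. Section 5 discusses normal ordering and the remaining values of $q$. The appendix gives the R-matrices.

## 1. Quantum planes and quantum matrices in $n$ dimensions

Let $V=\mathbb C^n$, $n\ge2$, let $e_{ij}$ be the matrix units and $P$ the flip. We consider $\hat R\in\operatorname{End}(V\otimes V)$ with
$$\hat R_1\hat R_2\hat R_1=\hat R_2\hat R_1\hat R_2,\qquad(\hat R-q)(\hat R+q^{-1})=0,\qquad q^2\ne-1,\tag{1}$$
where $\hat R_i$ acts in the factors $i,i+1$. Put $R=P\hat R$ and $\lambda=q-q^{-1}$. Let $\ell\le\infty$ be the multiplicative order of $q^2$. The parameter of [EO] is our $q^{-2}$.

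The $\hat R_i$ make $V^{\otimes m}$ a representation of the Hecke algebra $H_m$. Define
$$\Lambda^m=\bigcap_i\ker(\hat R_i+q^{-1}),\qquad\Sigma^m=\bigcap_i\ker(\hat R_i-q),\qquad S_m=\operatorname{End}_{H_m}(V^{\otimes m}).$$
These spaces are dual to the degree $m$ parts of an odd plane, an even plane, and the matrix algebra with relations $\hat RA_1A_2=A_1A_2\hat R$. We say that $\hat R$ is *of GL($n$) type* if $\dim\Lambda^m=\binom nm$ for all $m$. The basic examples are the multiparameter matrices
$$R_p=\sum_{i,j}p_{ij}\,e_{ii}\otimes e_{jj}+\lambda\sum_{i<j}e_{ij}\otimes e_{ji},\qquad p_{ii}=q,\quad p_{ij}p_{ji}=1\ \ (i\ne j).\tag{2}$$
The standard matrix $R_{\rm st}$ has $p_{ij}=1$ for $i\neq j$, and we write $V_0$ for $V$ equipped with it. An *automorphism* is a $g\in GL(V)$ such that $g\otimes g$ commutes with $\hat R$.

**i) Traces.** For an automorphism $g$ of any solution of (1) put
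$$\sigma_k=\operatorname{tr}(g^{\otimes k}|\Lambda^k),\qquad\Pi_g(z)=\sum_k\sigma_kz^k,\qquad\varphi_m=\operatorname{tr}(g^{\otimes m}\hat R_1\cdots\hat R_{m-1}).$$
These satisfy a Newton identity (cf. [IOP]):
$$(1+q^{-2}+\dots+q^{2-2m})\,\sigma_m=\sum_{k=0}^{m-1}(-q)^{k+1-m}\sigma_k\varphi_{m-k}.\tag{3}$$

Here is a proof valid for all $q$. Let $\theta_i=-q^{-1}\hat R_i$, $y_1=1$ and $y_k=1+y_{k-1}\theta_{k-1}$. The partial antisymmetrizer $y_k$ maps $\Lambda^{k-1}\otimes V$ into $\Lambda^k$ [Sk2, Lemma 2.1]. Let $t_k$ be the trace of $g^{\otimes m}y_k\theta_k\cdots\theta_{m-1}$ on $W_k=\Lambda^{k-1}\otimes V^{\otimes(m-k+1)}$. This operator maps $W_k$ into $W_{k+1}$, so its trace on $W_{k+1}$ is also $t_k$. Hence $t_m$ is the left side of (3), and the recursion for $y_k$ gives $t_k=t_{k-1}+(-q)^{k-m}\sigma_{k-1}\varphi_{m-k+1}$ with $t_0=0$. This proves (3). Summing over $m$,
$$1+\lambda\sum_{m\ge1}\varphi_mz^m=\frac{\Pi_g(-z/q)}{\Pi_g(-qz)}.\tag{4}$$

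**ii) Poincaré series.**

**Theorem 1.** *If $\hat R$ is of GL($n$) type, then $V^{\otimes m}\cong V_0^{\otimes m}$ as representations of $H_m$, for all $m$. In particular the even and odd planes and the matrix algebra have the classical Poincaré series.*

*Proof.* A trace on $H_m$ is determined by its values on products of elements $\hat R_i\hat R_{i+1}\cdots\hat R_j$ acting in disjoint sets of factors [GP, §8.2]. By (3) with $g=1$, the two representations therefore have the same character. For $\ell=1$ or $\infty$ the algebra $H_m$ is semisimple and we are done.

For other $\ell$ we tensor with the Steinberg module, an idea taken from the theory of abelian envelopes [BEO, Co]. We use three facts about finite-dimensional modules of Lusztig's quantum group.

* Every module endomorphism of $V_0^{\otimes m}$ comes from $H_m$ [DPS].
* The annihilator of $V_0^{\otimes m}$ in $H_m$ is generated by the antisymmetrizer on $n+1$ letters, and is zero for $m\le n$ [Hä].
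* The Steinberg module $\mathrm{St}$ is simple, projective and injective, at roots of unity of any order [Ne].

The antisymmetrizer maps $V^{\otimes(n+1)}$ into $\Lambda^{n+1}=0$. So every relation in $H_m$ which holds on $V_0^{\otimes m}$ holds on $V^{\otimes m}$. The module $\mathrm{St}$ is a composition factor, hence a summand, of some $V_0^{\otimes s}$. Choose $e\in H_s$ acting as a projector onto it. Then $e$ acts on $V^{\otimes s}$ as a projector of the same nonzero rank.

Let $\phi$ be any matrix with entries in $H_m$. For $V_0$ the image of $\phi\otimes e$ is $(\operatorname{im}\phi)\otimes\mathrm{St}$, which is projective and injective. Hence there is a matrix $\psi$ over $H_{m+s}$ with
$$(\phi\otimes e)\,\psi\,(\phi\otimes e)=\phi\otimes e$$
for $V_0$, and so also for $V$. In both cases the rank of $\phi\otimes e$ is the trace of the projector $(\phi\otimes e)\psi$. Thus $\phi$ has the same rank for $V$ and $V_0$.

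Taking for $\phi$ a presentation of a finite-dimensional $H_m$-module $M$, we get $\dim\operatorname{Hom}(M,V^{\otimes m})=\dim\operatorname{Hom}(M,V_0^{\otimes m})$. By Auslander's theorem [Bo], these dimensions, for all $M$, determine a finite-dimensional module up to isomorphism. ∎

The solutions C and C′ of [EO] have $\ell=3$ and $\dim\Lambda^2=3$, and $\Lambda^3$ is spanned by a nondegenerate tensor $F$. Nondegeneracy excludes $F\otimes v=w\otimes F\ne0$, so $\Lambda^4=0$. Theorem 1 therefore settles their Poincaré series.

**iii) Modules.** From now on $\hat R$ is of GL($n$) type, and a *module* is a finite-dimensional module over some $S_m$. The inclusions $S_{a+b}\subset S_a\otimes S_b$ define tensor products. The rules
$$R_{12,3}=R_{13}R_{23},\qquad R_{1,23}=R_{13}R_{12}\tag{5}$$
extend $R$ to elements of $S_a\otimes S_b$. So $R$ acts on $X\otimes Y$ for any two modules, and $PR:X\otimes Y\to Y\otimes X$ is a module map.

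By theorem 1, $S_m$ is isomorphic to the $q$-Schur algebra. The character $Y\mapsto\operatorname{ch}_Y$ therefore identifies its Grothendieck group with the symmetric polynomials of degree $m$ in $n$ variables. The character of a simple module has a unique highest weight, of multiplicity one [Do].

For an automorphism $g$ define the multiset $\xi(g)$ by $\Pi_g(z)=\prod_{i=1}^n(1+\xi_iz)$. Since $g^{\otimes m}\in S_m$, $g$ acts on every module, and
$$\operatorname{tr}(g|Y)=\operatorname{ch}_Y(\xi(g)).\tag{6}$$
Indeed, this holds for the modules $\Lambda^{k_1}\otimes\dots\otimes\Lambda^{k_r}$, and these span the Grothendieck group.

## 2. The characteristic matrix

From here on we assume that
$$\ell=\infty,\quad\text{or}\quad6\ell^2>\pi^2(n^3-n),\quad\text{or}\quad\ell\text{ has a prime factor}>2n.\tag{7}$$
Each case implies $\ell\ge2n\ge4$.

**i) Definition.** The generator $F$ of $\Lambda^n$ is nondegenerate in its last index ([Gu], and [Sk2, Lemma 2.4] for all $q$). The operator $R$ on $V^{\otimes n}\otimes V$ maps $F\otimes V$ bijectively to itself. Writing this out by (5) and contracting the first $n-1$ indices gives an inverse of the partial transpose of $R$. Thus $\hat R$ is skew-invertible. So is $\hat R^{-1}$, which is of GL($n$) type with parameter $q^{-1}$. By [GPS, §2] there is then a unique matrix $K$ with
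$$\operatorname{tr}_1(K_1\hat R_{12})=q^n\cdot1,\tag{8}$$
and $K$ is an automorphism. It plays the part of the matrix $XQ$ of [EO].

For $g=K$ we have $\varphi_m=q^{n(m-1)}\operatorname{tr}K$. So the only possible finite pole of (4) is a simple one at $z=q^{-n}$. For the multiplicities in $\xi(K)$ this means
$$\operatorname{mult}(\xi)\le\operatorname{mult}(q^2\xi)+\delta_{\xi,\,q^{n-1}}.\tag{9}$$
Since $\ell>n$, repeated multiplication by $q^2$ leads from any member of $\xi(K)$ to $q^{n-1}$ in fewer than $n$ steps. In particular $q^{n+1}$ is not a member, so all multiplicities are at most one. Hence
$$\xi(K)=(q^{1-n},q^{3-n},\dots,q^{n-1}).\tag{10}$$
It remains to compare $\xi(K)$ with the eigenvalues of $K$.

**ii) Tori of automorphisms.** *Let $G$ be a diagonalizable algebraic group of automorphisms, let $\beta_1,\dots,\beta_n$ be the weights of its identity component $G^0$ on $V$, and let $u\in G$ have finite order. There are roots of unity $\zeta_i$, all equal to 1 if $u=1$, with*
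$$\xi(ut)=(\zeta_1\beta_1(t),\dots,\zeta_n\beta_n(t)),\qquad t\in G^0.\tag{11}$$

First let $g\in G$ have eigenvalues of modulus one. By (6),
$$\prod_i(1-\xi_i(g)z)^{-1}=\sum_m\operatorname{tr}(g|\Sigma^m)z^m .$$
By theorem 1 this converges for $|z|<1$. Also $|\prod_i\xi_i(g)|=1$, so all $|\xi_i(g)|=1$. The $\xi_i(u)$ are algebraic integers whose conjugates occur in the multisets $\xi(u^j)$. By Kronecker's theorem they are roots of unity.

One-parameter subgroups are Zariski dense in $G^0$, and $\xi(u)$ has finitely many orderings. So it suffices to prove (11) along a one-parameter subgroup $\gamma(t)$, $t\in\mathbb C^*$, with weights $d_1\le\dots\le d_n$.

The $\sigma_k$ of $u\gamma(t)$ are Laurent polynomials in $t$. Write the Puiseux expansions at $0$ as $\xi_i(t)\sim c_it^{r_i}$, with $r_1\le\dots\le r_n$ and $|c_i|$ nonincreasing among equal $r_i$. Call $k$ a vertex if $r_k<r_{k+1}$ or $k=n$. At a vertex, $c_1\cdots c_k$ is the lowest coefficient of $\sigma_k$.

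Suppose that $|c_1\cdots c_k|\ge1$ at all vertices. By the ordering of the $|c_i|$ it then holds for all $k$. The function
$$\rho_k(t)=|t|^{-r_1-\dots-r_k}\max_{|I|=k}\ \prod_{i\in I}|\xi_i(t)|$$
is continuous on the closed unit disc and subharmonic inside. It equals 1 on the circle and $|c_1\cdots c_k|\ge1$ at the centre. By the maximum principle $\rho_k\equiv1$ for all $k$. So the branches $\xi_i(t)t^{-r_i}$ have constant modulus, and $\xi_i(t)=c_it^{r_i}$ exactly.

For $u=1$ the supposition holds, because the coefficients of $\sigma_k$ are integers. Setting $t=1$ gives $c_i=1$, and $\sigma_1=\sum t^{d_i}$ gives $r_i=d_i$. Thus the weights of $\gamma$ on $\Lambda^k$ are the sums of $k$ of the $d_i$. In particular the lowest weight space is a line if $d_k<d_{k+1}$ or $k=n$.

For general $u$ the Newton polygon is therefore the same, with vertex coefficients of modulus one. So the supposition holds again, and (11) follows.

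**iii) Eigenvalues.** *There is a basis of $V$, unique up to rescaling, with*
$$Ke_i=q^{2i-n-1}e_i.\tag{12}$$

These $n$ numbers are distinct, so it suffices to find the eigenvalues of the semisimple part $K_s$. Let $G$ be the Zariski closure of the group generated by $K_s$. Write $K_s=ut_0$, with $u$ of finite order and the powers of $t_0$ dense in $G^0$. By (10) and (11) we can number the weights so that $\zeta_i\beta_i(t_0)=q^{2i-n-1}$.

If $\ell=\infty$, the $\beta_i$ are distinct. The identity $\operatorname{tr}(ut)=\sum\zeta_i\beta_i(t)$ shows that $u$ acts on the line of weight $\beta_i$ by $\zeta_i$. This gives (12).

If $\ell<\infty$, all $\beta_i(t_0)$ are roots of unity. Hence so are the eigenvalues $\kappa_i$ of $K$, and $\sum\kappa_i=\sum q^{2i-n-1}$.

Suppose $6\ell^2>\pi^2(n^3-n)$. After a field automorphism of $\mathbb C$ and possibly a change of sign of $\hat R$ and $q$, we have $q=\exp(\pi\sqrt{-1}/\ell)$. Then
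$$\sum_i(1-\operatorname{Re}\kappa_i)=\sum_i\Big(1-\cos\frac{(2i-n-1)\pi}{\ell}\Big)\le\frac{\pi^2(n^3-n)}{6\ell^2}<1.$$
So $\kappa_i=\exp(2\pi\sqrt{-1}\,d_i/N)$ for some $N$ and integers $|d_i|<N/4$. A relation $\kappa_i\kappa_j=\kappa_k\kappa_l$ now implies $d_i+d_j=d_k+d_l$. Hence $\operatorname{diag}(t^{d_i})$ is a one-parameter group of automorphisms containing $K_s$. By (11), $\xi(K)=(\kappa_i)$.

Finally suppose that $\ell$ has a prime factor $>2n$. Mann's theorem [Ma] says that in a minimal vanishing sum of $k$ roots of unity, the order of the quotient of two terms has only prime factors $\le k$. Split the $2n$ terms $q^{2i-n-1}$ and $-\kappa_i$ into minimal vanishing sums. No two terms of the first kind lie in the same sum. By counting, each is paired with exactly one $-\kappa_j$. This completes the proof of (12).

## 3. Gauss decomposition and twisting

Give $e_i$ the degree $i$. Since $\hat R$ commutes with $K\otimes K$ and $\ell\ge2n$, it preserves the total degree. So all modules are graded. By (6) and (11) the graded dimension of $Y$ is $\operatorname{ch}_Y(t,t^2,\dots,t^n)$. Consequently *the component of lowest degree of a simple module is a line.*

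A *Gauss decomposition* of an invertible operator on $X\otimes Y$ is a factorization $LU$ in which $L-1$ strictly raises the degree in $X$ and $U$ does not raise it. It exists if and only if the compressions of the operator to all $X_{\le d}\otimes Y$ are invertible, and it is then unique. By Gaussian elimination, $L$ and $U$ lie in every algebra containing the operator and the degree projectors of $X$. We write $R^{\le d}$ for the compressions of $R$.

**i) The first block.** Let $X$ be simple, with lowest vector $v$ and corresponding coordinate $v^*$. *Then $c=(v^*\otimes1)R(v\otimes1)$ is invertible on every module $Y$.*

Let $\nu(Y)$ count the nonzero eigenvalues of $c$ on $Y$, with multiplicity. It is additive in exact sequences. By (5), $c$ acts on $Y\otimes Z$ as $c\otimes c$ plus terms lowering the degree in $Y$, so $\nu$ is multiplicative. If $Y$ is simple with lowest vector $w$, then $v\otimes w$ is an eigenvector of $R$, so $\nu(Y)\ge1$.

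A simple $S_m$-module has dimension at most $(\dim S_m)^{1/2}$. Counting composition factors, as in [COT], we get
$$\nu(V)^m=\nu(V^{\otimes m})\ge n^m\binom{n^2+m-1}{m}^{-1/2}.$$
Letting $m\to\infty$ gives $\nu(V)=n$. So $c$ is invertible in every $S_m$.

**ii) The other blocks.** *$R$ has a Gauss decomposition on every $X\otimes Y$.*

It suffices to treat simple $X$. Shift degrees so that $v$ has degree 0. We prove that $R^{\le d}$ is invertible by induction on $d$, for all simple $X$ at once. The case $d=0$ is i).

Let $z\in X_{\le d}\otimes Y$ satisfy $Rz\in X_{>d}\otimes Y$. Then $R_{13}R_{23}(v\otimes z)$ lies in $(X\otimes X)_{>d}\otimes Y$. So $v\otimes z$ is killed by $R^{\le d}$ on $(X\otimes X)\otimes Y$.

Let $cv=\omega v$. The module endomorphism $PR-\omega$ of $X\otimes X$ has image $X'$ in degrees $\ge1$. By induction, applied to the composition factors of $X'$, the operator $R^{\le d}$ is invertible on $X'_{\le d}\otimes Y$. It commutes with $(PR-\omega)\otimes1$, which therefore kills $v\otimes z$.

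Write $z=\sum u_k\otimes y_k$ with independent $y_k$. Then $PR(v\otimes u_k)=\omega\,v\otimes u_k$. Applying $1\otimes v^*$ gives $cu_k=v^*(u_k)\,cv$, so $u_k\in\mathbb Cv$ by i). Thus $z=v\otimes y$ with $cy=0$, and $z=0$.

**iii) The cocycle equation.** Write $R=LU$, with factors in $S_a\otimes S_b$, and put $J=L_{21}^{-1}$. Then $J-1$ strictly lowers the degree of the first factor. On a product of three modules let $\delta_i$ denote the change of degree in factor $i$, so that $\delta_1+\delta_2+\delta_3=0$. We claim that
$$J_{12,3}=J_{23}+(\text{terms with }\delta_1<0),\qquad J_{1,23}=J_{12}+(\text{terms with }\delta_3>0),\tag{13}$$
$$J_{12}J_{12,3}=J_{23}J_{1,23}.\tag{14}$$

By (5), $R_{3,12}=L_{32}\,(U_{32}L_{31})\,U_{31}$. The bracket lies in the algebra of operators with $\delta_1\le0\le\delta_2$, and its part with all $\delta_i=0$ is invertible. So it has a Gauss decomposition $L'U'$, with respect to the degree of factor 3, inside this algebra. Hence
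$$L_{3,12}=L_{32}L',\qquad U_{3,12}=U'U_{31}.$$
All terms of $L'-1$ have $\delta_3>0$ and $\delta_2\ge0$, so $\delta_1<0$. This gives the first formula in (13). Also $U_{3,12}$ has $\delta_3\le0\le\delta_2$.

Likewise $R_{23,1}=L_{21}\,(U_{21}L_{31})\,U_{31}$, where the bracket has $\delta_2\le0\le\delta_3$. Decomposing it with respect to the total degree of factors 2 and 3 gives the second formula in (13). It also shows that $U_{23,1}$ has $\delta_2\le0\le\delta_1$.

The Yang–Baxter equation reads $R_{3,12}R_{21}=R_{23,1}R_{32}$. Since $PR$ is a module map, $U_{3,12}R_{21}=R_{21}U_{3,21}$ and $U_{23,1}R_{32}=R_{32}U_{32,1}$. Therefore
$$(L_{3,12}L_{21})(U_{21}U_{3,21})=(L_{23,1}L_{32})(U_{32}U_{32,1}).$$
On each side the first bracket has $\delta_1\le0\le\delta_3$ and diagonal part 1, while the second has $\delta_3\le0\le\delta_1$. Such a factorization is unique. So the first brackets agree, which is (14).

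**iv) Untwisting.** The operator $R^0=J_{21}RJ^{-1}=UJ^{-1}$ does not raise the first degree. On $V\otimes V$ we have $PR^0=J\hat RJ^{-1}$, so the Hecke relation gives
$$R^0-(R^0_{21})^{-1}=\lambda P.$$
The second term does not lower the first degree. Hence $R^0$ has the form (2), except that $p_{ii}=-q^{-1}$ is still possible. This is excluded by $\dim\Lambda^2=\binom n2$. Thus
$$R=J_{21}^{-1}R_pJ\quad\text{on }V\otimes V.\tag{15}$$

Define $\mathcal J_1=1$ and $\mathcal J_{a+b}=(\mathcal J_a\otimes\mathcal J_b)J$ on $V^{\otimes a}\otimes V^{\otimes b}$. By (14) this is independent of the splitting. For $m\ge3$ we can choose a splitting which does not separate $i$ from $i+1$. By induction, $\mathcal J_m$ therefore conjugates each $\hat R_i$ into $(PR_p)_i$. We use it to identify our modules with those belonging to $R_p$.

Diagonal matrices are automorphisms of $R_p$. So all modules acquire weights in $\mathbb Z^n=\bigoplus\mathbb Z\varepsilon_i$, refining the degree. An element $x\in S_{a+b}$ acts on the tensor product belonging to $R_p$ by $x^0=JxJ^{-1}$. On any two modules $R^0$ is the operator built from $R_p$ by (5). Its part $D$ which preserves both degrees multiplies a product of vectors of weights $\mu,\nu$ by
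$$p(\mu,\nu)=\prod_{i,j}p_{ij}^{\mu_i\nu_j}.$$
With the standard scalar product, $p(\mu,\mu)=q^{(\mu,\mu)}$ and $p(\mu,\nu)p(\nu,\mu)=q^{2(\mu,\nu)}$.

Fixing a module and a matrix entry in the second factor of $J$ leaves an operator $x$ acting on all modules. We call it a *first leg* of $J$, and define *second legs* $y$ in the same way. On $X\otimes Y$,
$$\begin{aligned}
x^0&=1\otimes x+(\text{terms with }\delta_1<0)=D_{21}(x\otimes1)D_{21}^{-1}+(\text{terms with }\delta_2<0),\\
y^0&=y\otimes1+(\text{terms with }\delta_2>0)=D_{21}(1\otimes y)D_{21}^{-1}+(\text{terms with }\delta_1>0).
\end{aligned}\tag{16}$$
The first expression in each line follows from (13). The second follows from the first, taken on $Y\otimes X$, by conjugation with $PR^0$.

The same formulas hold for the legs of $\tilde J=D^{-1}U=D^{-1}R^0J$. Indeed $R_{21}^{-1}=\tilde J_{21}^{-1}(D_{21}^{-1}J)$ is the Gauss decomposition belonging to $\hat R^{-1}$, so $\tilde J$ satisfies (13).

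## 4. Solutions for GL(n)

Let $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$. A *Belavin–Drinfeld triple* is given by a subset $\Gamma\subset\{1,\dots,n-1\}$ and an injection $T:\Gamma\to\{1,\dots,n-1\}$ without cycles or fixed points, such that $(\alpha_{Ti},\alpha_{Tj})=(\alpha_i,\alpha_j)$. We call the parameters $p$ of (2) *compatible* with $T$ if
$$p(\alpha_i-\alpha_{Ti},\mu)=q^{2(\alpha_i,\mu)}\qquad(i\in\Gamma,\ \mu\in\mathbb Z^n).\tag{17}$$

**Theorem 2.** *Assume (7). Up to a change of basis of $V$, the R-matrices of GL($n$) type with parameter $q$ correspond bijectively to the pairs $(T,p)$ of a Belavin–Drinfeld triple and compatible parameters. The R-matrix of $(T,p)$ is the GGS matrix (23). For each $T$ the compatible $p$ form a coset of a torus of dimension $\binom{n-|\Gamma|}2$.*

| $n$ | $\#\Gamma=0$ | $\#\Gamma=1$ | $\#\Gamma=2$ | $\#\Gamma=3$ |
|---|---|---|---|---|
| 2 | 1 (1) | | | |
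| 3 | 1 (3) | 2 (1) | | |
| 4 | 1 (6) | 6 (3) | 2 (1) | |
| 5 | 1 (10) | 12 (6) | 16 (3) | 4 (1) |

**Table 1: number of families at fixed $q$, with their dimension in brackets**

For $n=3$ these are the solutions of type B in [EO], with their twists and transposes.

To prove the theorem we determine $J$ on $V\otimes V$. Let $J^d$ be its part lowering the first degree by $d$. On $V^{\otimes3}$ put $\Phi=J_{12}J_{12,3}J_{12}^{-1}$ and $\Psi=J_{23}J_{1,23}J_{23}^{-1}$. Then (14) becomes
$$\Phi J_{12}=\Psi J_{23}.\tag{18}$$
A superscript $r,s$ will denote the part with $\delta_1=-r$ and $\delta_3=s$. By (16), $\Phi^{r,s}$ and $\Psi^{s,r}$ vanish unless $0\le r\le s$, and
$$\Phi^{0,s}=J^s_{23},\quad\Phi^{s,s}=D_{21}J^s_{13}D_{21}^{-1},\qquad\Psi^{s,0}=J^s_{12},\quad\Psi^{s,s}=D_{32}J^s_{13}D_{32}^{-1}.\tag{19}$$

### 4.1 Degree one

This step parallels the classical analysis in [BD]. Put $E_i=e_{i,i+1}$ and $F_i=\lambda p_{i+1,i}\,e_{i+1,i}$. For some matrix $\tau$ we have
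$$J^1=\sum_{i,j}\tau_{ij}E_i\otimes F_j,\qquad\tilde J^1=\sum_{i,j}(1+\tau)_{ij}E_i\otimes F_j.$$
Let $a_i$ and $b_i$ be the diagonal matrices with entries
$$a_i(k)=p(\varepsilon_k,\alpha_i),\qquad b_i(k)=p(\alpha_i,\varepsilon_k)^{-1}.$$
Then $[E_i,F_j]=\delta_{ij}(a_i-b_i)$. By (19), the part $1,1$ of (18) is
$$\tau_{ij}(a_i-b_j)+\sum_l\tau_{il}\tau_{lj}(a_l-b_l)=0.$$
With $a(k)=\operatorname{diag}(a_i(k))_i$ and $b(k)=\operatorname{diag}(b_i(k))_i$ this reads
$$(1+\tau)\,a(k)\,\tau=\tau\,b(k)\,(1+\tau),\qquad k=1,\dots,n.\tag{20}$$
So the subspace
$$W=\{(\tau z,(1+\tau)z)\}=\{(u,w):(1+\tau)u=\tau w\}\subset\mathbb C^{n-1}\oplus\mathbb C^{n-1}$$
is invariant under the commuting diagonal operators $a(k)\oplus b(k)$.

Suppose $a_i=a_j$ or $b_i=b_j$ with $i\ne j$. Then $\mu=\alpha_i-\alpha_j$ has $q^{(\mu,\mu)}=p(\mu,\mu)=1$. This is impossible, since $(\mu,\mu)$ is 4 or 6 and $\ell\ge4$. Hence each joint eigenspace involves at most one $u_i$ and at most one $w_j$. Therefore $W$ is defined by equations of the forms
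$$u_i=0,\qquad w_j=0,\qquad u_i=c_iw_j\quad(c_i\ne0,\ a_i=b_j),$$
with no variable occurring twice.

For each equation of the last form put $i\in\Gamma$ and $Ti=j$. The condition $a_i=b_{Ti}$ is (17). If $T$ had a cycle or fixed point with smallest member $k$, the product of (17) over it, with $\mu=\varepsilon_k$, would give $q^2=1$. Setting $\mu=\alpha_j-\alpha_{Tj}$ in (17) and symmetrizing in $i,j$ gives $q^{2(\alpha_{Ti},\alpha_{Tj})}=q^{2(\alpha_i,\alpha_j)}$. For $i\ne j$ both scalar products are $0$ or $-1$, so they agree. Thus $T$ is a Belavin–Drinfeld triple.

The indices split into maximal strings $i_1\to\dots\to i_r$ under $T$, with $r\ge1$. The map $(u,w)\mapsto w-u$ is bijective on $W$, so each string carries exactly $r$ equations. Besides its $r-1$ links it thus has either $u_{i_r}=0$ or $w_{i_1}=0$.

In the second case $W$ contains the vector whose only nonzero coordinate is $u_{i_r}$. Then column $i_r$ of $1+\tau$ vanishes, which we exclude in 4.2. So the first case holds for all strings. After rescaling the $e_i$ we have $c_i=1$, and
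$$J^1=\sum_i\sum_{r\ge1}E_i\otimes F_{T^ri},\tag{21}$$
summed over those $r$ for which $T^ri$ is defined.

### 4.2 Exclusion of the opposite strings

Call a subspace $Z$ of a module *stable* if $R$ preserves $X\otimes Z$ for every module $X$. Then $L$, $U$ and $D$ preserve $X\otimes Z$ too. In particular $Z$ is invariant under the unital algebra $\mathcal N$ generated by the first legs of $J$. Tensor products of stable subspaces are stable, and so are preimages under module maps. By (5) the second legs of $R$ span an algebra. Applied to a vector, they give the smallest stable subspace containing it.

A stable subspace of $\Lambda^m$ is spanned by weight vectors. Indeed it is invariant under the second legs $p(\varepsilon_i,\cdot)$ of $D$. These separate the weights of $\Lambda^m$, because a nonzero difference $\mu$ of two weights has $0<(\mu,\mu)/2<\ell$, and so $p(\mu,\mu)\ne1$.

**i) Stable subspaces of $V$.** *If a stable $V'\subset V$ contains $e_k$ with $k<n$, it contains $e_{k+1}$.*

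Let $V'$ be spanned by the $e_i$, $i\in I$. We have $\hat R(V\otimes V')=V'\otimes V$. By the Hecke relation $\hat R$ preserves the intersection $V'\otimes V'$ of these two spaces. When (8) is applied to a vector of $V'$, only the indices in $I$ contribute to the trace. So the restrictions of $\hat R$ and $K$ satisfy (8), with the same constant $q^n$.

The operators $\mathcal J_m$ preserve $V'^{\otimes m}$ and the degree. Hence the polynomial $\Pi_K$ of the restriction can be computed with $R_p$, and equals $\prod_{i\in I}(1+q^{2i-n-1}z)$. The derivation of (9) applies to it and gives the assertion.

**ii) No column of $1+\tau$ vanishes.** Suppose column $k$ does. We construct a stable subspace contradicting i).

By (16), a leg of degree $\pm1$ which vanishes on $X$ and $Y$ vanishes on $X\otimes Y$. Otherwise it would change the total degree by at least 2. The same holds for weight components of degree $\pm1$ of legs. By assumption, the part of $\tilde J$ of weight $-\alpha_k$ in the second factor vanishes on $V\otimes V$. Applying the remark to first legs and then to second legs, we see that this part of $\tilde J$, and hence of $U$, vanishes on all modules.

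Put $m=n-k$. Let $f\in\Lambda^{m-1}$ be a nonzero vector of weight $\varepsilon_{k+2}+\dots+\varepsilon_n$. For $i\le k+1$ let $f_i\in\Lambda^m$ be a nonzero vector whose weight is that of $f$ plus $\varepsilon_i$. The vectors $f$ and $f_{k+1}$ span the components of highest degree. Let $Y$ and $Z$ be the smallest stable subspaces containing $f$ and $f_k$, respectively.

The coordinate of $f_{k+1}$ vanishes on $U(X\otimes f_k)$, and $L$ does not change this coordinate. Hence $f_{k+1}\notin Z$. Also $U(X\otimes f)=X\otimes f$, so $R(X\otimes f)=L(X\otimes f)$ and $Y=\mathcal Nf$.

The antisymmetrizer gives module maps $\pi:V\otimes\Lambda^{m-1}\to\Lambda^m$ and $\pi':\Lambda^{m-1}\otimes V\to\Lambda^m$. The maps $\pi J^{-1}$ and $\pi'J^{-1}$ are their counterparts for $R_p$. They preserve weights, and send $e_i\otimes f$ and $f\otimes e_i$ to nonzero multiples of $f_i$ for $i\le k+1$. Note that $J$ fixes $e_i\otimes f$.

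Let $V_1$ be spanned by those $e_i$ with $i\le k$ and $f_i\in Z$. It contains $e_k$. We claim that it is invariant under every first leg $x$ of $J$. Let $e_l\in V_1$. By (16),
$$x^0(f\otimes e_l)=f\otimes xe_l+(\text{terms }f'\otimes e_j\text{ with }\deg f'<\deg f,\ j\le l).$$
None of the extra terms has the weight of an $f_i$ with $i\le k$. So for $i\le l$ the coefficient of $f_i$ in $xf_l\in Z$ is a nonzero multiple of the entry $x_{il}$ of $x$ on $V$. Since $Z$ is spanned by weight vectors, $x_{il}\ne0$ implies $e_i\in V_1$. This proves the claim.

The subspace $M=\pi^{-1}(Z)$ is stable and contains $V_1\otimes f$. By the claim and $J_{12,3}=J_{12}^{-1}J_{23}J_{1,23}$, the algebra $\mathcal N$ preserves $V_1\otimes\Lambda^{m-1}$. It also preserves the stable subspace $V\otimes Y$, hence $V_1\otimes Y$. For $x\in\mathcal N$ and $e_l\in V_1$, (13) now gives
$$x(e_l\otimes f)\ \in\ e_l\otimes xf+\sum_{i<l,\ e_i\in V_1}e_i\otimes Y.$$
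The left side lies in $M$. Induction on $l$ shows $V_1\otimes Y\subset M$.

Finally let $V'=\{v\in V:v\otimes Y\subset M\}$. The operator $R_{1,23}^{-1}=R_{12}^{-1}R_{13}^{-1}$ preserves $X\otimes M$, and $R_{13}^{-1}$ maps $X\otimes V'\otimes Y$ onto itself. Hence $R^{-1}(X\otimes V')\otimes Y\subset X\otimes M$, so $V'$ is stable. It contains $e_k$. It does not contain $e_{k+1}$, because $f_{k+1}\notin Z$. This contradicts i), and (21) is proved.

### 4.3 Higher degrees

The weights $\alpha_i-\alpha_{Ti}$, $i\in\Gamma$, are linearly independent. Let $\mathcal C_T$ be the set of their nonempty sums, with repetitions allowed, and choose an integral linear form $h$ equal to 1 on each of them. Call an operator *positive* if all its weights lie in $\mathcal C_T$.

*For $d\ge1$, the operators $J^d$ and $\Phi^{r,d}$ are positive and are determined by $(T,p)$.*

For $d=1$ this follows from (19) and (21). Let $d\ge2$ and assume it in lower degrees. The equation $\Psi=\Phi J_{12}J_{23}^{-1}$ shows that the $\Psi^{r,s}$ with $0<r<d$ are determined and positive. Then $\Phi=\Psi J_{23}J_{12}^{-1}$ gives, for $0<r<d$,
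$$\Phi^{r,d}=(J_{12}J_{23}^dJ_{12}^{-1})^{r,d}+(\text{determined positive terms}).\tag{22}$$
Every summand of the first term contains, besides $J^d_{23}$, at least one factor $J_{12}^{s}$, and all such factors have $0<s<d$.

For a first leg $x$, the operator $x^0$ on $V\otimes V$ commutes with $PR_p$. Let $k<i<l$, and take the entry of this relation from $e_i\otimes e_l$ to $e_i\otimes e_k$. With (16) it reads
$$\lambda\,x_{kl}=p_{il}\,(x^0)^{ik}_{li}-p_{ki}\,(x^0)^{ki}_{il},$$
where upper indices label rows. For $l-k=d$, this expresses $J^d$ through the $\Phi^{r,d}$ with $0<r<d$, by a linear map which preserves weights.

Inserting (22) gives $J^d=N(J^d)+J'$. Here $J'$ is determined and positive, and $N$ is a determined linear map which shifts weights by elements of $\mathcal C_T$. It strictly increases $h$, so it is nilpotent. Thus $J^d=(1-N)^{-1}J'$ is determined and positive. By (19) and (22), so are all $\Phi^{r,d}$.

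By (15), $R$ is $R_p$ plus positive terms, and is determined by $(T,p)$. Conversely, $R$ determines the basis (12) up to rescaling, and rescaling changes neither $p$ nor $T$. So $(T,p)$ is a complete invariant.

### 4.4 Existence

For every triple the linear equations
$$s(\alpha_i-\alpha_{Ti},\mu)=\tfrac12(\alpha_i+\alpha_{Ti},\mu)\qquad(i\in\Gamma,\ \mu\in\mathbb Z^n)$$
have a solution among the complex antisymmetric forms $s$ [BD]. Fix $\log q$. Then $p_{ij}=q^{2s_{ij}+\delta_{ij}}$ is compatible with $T$. The other compatible $p$ are its multiples by alternating bicharacters of $\mathbb Z^n/\langle\alpha_i-\alpha_{Ti}\rangle$. This lattice is free of rank $n-|\Gamma|$. That gives the torus of theorem 2, and shows that every compatible $p$ comes from some $s$.

The matrix (23) for $(T,s)$ satisfies (1) by [Sch]. It preserves the degree and equals $R_p$ plus positive terms. Conjugation by $t^h\otimes t^h$, with $t\to0$, degenerates it to $R_p$. For $m\le n+1<\ell$ the space $\Lambda^m$ is the image of an idempotent of $H_m$, so its dimension does not change in the limit. Hence the matrix is of GL($n$) type. The positive terms do not contribute to (8) for diagonal $K$, so its characteristic matrix is that of $R_p$, namely (12).

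Let $(T',p')$ be its invariant. The part of weight zero gives $p'=p$. By Gaussian elimination the weights of $J$ lie in $\mathcal C_T\cup\{0\}$, so (21) gives $\mathcal C_{T'}\subset\mathcal C_T$. Each $\alpha_i-\alpha_{Ti}$ is the weight of a nonzero entry of (23), so 4.3 gives $\mathcal C_T\subset\mathcal C_{T'}$. These free semigroups then have the same generators, and $T'=T$. This completes the proof of theorem 2. ∎

## 5. Normal ordering and the remaining values of $q$

All quantum groups in theorem 2 admit a normal ordering. Give $A^i_j$ the degree $h(\varepsilon_i-\varepsilon_j)$. By 4.3 the defining relations are those for $R_p$ plus terms of lower degree. Order monomials of equal length first by this degree, and then lexicographically as for $R_p$. The relations then replace each anti-ordered product by smaller monomials. So the ordered monomials span the algebra, and by theorem 1 they form a basis. All solutions also have a classical limit, obtained from (23) by letting $\log q\to0$ at fixed $s$.

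Theorem 1 holds for all $q^2\ne-1$, but theorem 2 needs some restriction on $q$. Already for $n=3$ it fails at $\ell=1$, by the Jordanian solutions of [EO], and at $\ell=3$, by the solutions C and C′, which have no normal ordering. The value $\ell=2$ was excluded in (1).

For given $n$ this leaves the orders $4\le\ell\le\pi\sqrt{(n^3-n)/6}$ with no prime factor above $2n$. We expect theorem 2 to hold for them, but have not proved it. Sections 3 and 4 use (7) only through (12) and $\ell\ge2n$. For $\ell\ge2n$ the missing step is therefore the computation of the eigenvalues of $K$.

## Appendix: R-matrices

We give the GGS matrix in the transpose of the form in [Sch, §1.2]. For $\alpha=\varepsilon_i-\varepsilon_j$ put $e_\alpha=e_{ij}$. Extend $T$ additively to the positive roots spanned by the $\alpha_i$, $i\in\Gamma$. Write $\alpha\prec\beta$ if $\beta=T^r\alpha$ for some $r\ge1$.

Let $\alpha$ be a sum of $d$ simple roots. Put $\operatorname{sgn}(\alpha,\beta)=(-1)^{d-1}$ if $T^r$ reverses their order, and $\operatorname{sgn}(\alpha,\beta)=1$ otherwise. Define
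$$B=\sum_{\alpha\prec\beta}\operatorname{sgn}(\alpha,\beta)\,(e_\alpha\otimes e_{-\beta}-e_{-\beta}\otimes e_\alpha),$$
$$r_0=\frac12\sum_ie_{ii}\otimes e_{ii}+\sum_{i<j}e_{ij}\otimes e_{ji},\qquad C=Br_0+r_0B+B^2.$$
Let $\tilde B$ have the entries $B^{ik}_{jl}\,q^{B^{ik}_{jl}C^{ik}_{jl}}$, without summation, and let $q^s=\sum q^{s_{ij}}e_{ii}\otimes e_{jj}$ with $s$ as in 4.4. Then
$$R=q^s\,(R_{\rm st}+\lambda\tilde B)\,q^s.\tag{23}$$
By [Sch, Theorems 1.1 and 1.2], $PR$ satisfies the braid and Hecke relations. The entries are entire functions of $\log q$, so these identities hold for all its complex values.
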